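\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sinf}{S^2_{\infty}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Nt}{\widetilde N}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Gcal}{\mathcal G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Which hyperbolic 3-manifolds contain closed quasi-Fuchsian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete hyperbolic $3$-manifold, of any volume, contains an immersed closed quasi-Fuchsian surface if and only if the set of endpoints of its bounded geodesic rays is not totally disconnected. For finitely generated fundamental groups we also give a topological classification. This answers a question of Agol.
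\end{abstract}

\maketitle

The \emph{bounded limit set} $\Lambda_b(\Gamma)\subset\Sinf$ of a discrete group $\Gamma$ of isometries of $\HH^3$, also called the uniformly conical limit set, consists of the endpoints of those geodesic rays that have bounded image in $\HH^3/\Gamma$. A \emph{closed QF subgroup} of $\Gamma$ is a quasi-Fuchsian subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least $2$. When $\HH^3/\Gamma$ is a manifold, such a subgroup is carried by a $\pi_1$-injective immersion of the surface. Its limit set is a Jordan curve in $\Lambda_b(\Gamma)$. We show that this gives the only obstruction to finding one.

\begin{theorem}\label{main}
Suppose $\Gamma$ is a discrete group of isometries of $\HH^3$, not necessarily finitely generated. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Gamma$ has a closed QF subgroup.
\item[(b)] $\Lambda_b(\Gamma)$ contains a Jordan curve.
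\item[(c)] $\Lambda_b(\Gamma)$ is not totally disconnected.
\end{enumerate}
If $\Gamma$ is geometrically finite they are also equivalent to:
\begin{enumerate}
\item[(d)] The limit set of $\Gamma$, with the parabolic fixed points deleted, is not totally disconnected.
\end{enumerate}
\end{theorem}

For cusped manifolds of finite volume, (a) is a theorem of Masters and Zhang \cite{MZ1}, \cite{MZ2}, of which Baker and Cooper \cite{BC} gave a second proof. For closed manifolds it is due to Kahn and Markovic \cite{KM}. The finite-volume theorem has since been sharpened by Cooper and Futer \cite{CF} and by Kahn and Wright \cite{KW}; see also \cite{HRW}, \cite{LRS}. Agol asked which Kleinian groups have closed QF subgroups, and pointed out that the difficulty is caused by parabolics \cite[Problem 3.7]{DHM}. Kerber \cite{Ke} treated books of $I$-bundles.

Here is the answer in topological terms. From now on a \emph{Kleinian group} is a discrete, torsion-free subgroup of $PSL(2,\mathbb C)$. A \emph{degenerate surface group} is a Kleinian group that is isomorphic to the group of a closed orientable surface of genus at least $2$, has no parabolics, and is not QF. A finitely generated Kleinian group is \emph{dismantlable} if it can be reduced to abelian groups and degenerate surface groups by cutting compact cores along discs, cutting them along annuli with parabolic core curve, and taking double covers; see (\ref{dismantlable}).

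\begin{theorem}\label{classification}
A finitely generated Kleinian group has a closed QF subgroup if and only if it is not dismantlable.
\end{theorem}

Both theorems rest on the next one. A \emph{parabolic annulus} in a compact core $M$ is a map $(S^1\times I,S^1\times\partial I)\to(M,\partial M)$ whose core curve is parabolic and whose spanning arc is not homotopic rel endpoints into $\partial M$. One exists exactly when some parabolic preserves two boundary components of the universal cover $\Mt$. A manifold of finite volume has none.

\begin{theorem}\label{noannuli}
Suppose $\Gamma$ is a finitely generated, non-abelian Kleinian group whose compact core has incompressible boundary and no parabolic annulus. Then either $\Gamma$ has a closed QF subgroup, or it contains a degenerate surface group with index at most $2$.
\end{theorem}

For example, this applies to every complete hyperbolic structure on the interior of a compact acylindrical manifold. In such a structure a whole pants decomposition of the boundary may be parabolic, and then no boundary component is QF.

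To prove (\ref{noannuli}) we regard the rank-$1$ cusps as curves on $\partial M$. A \emph{screen} is a periodic subset of $\Mt$ which is used to separate the two ends of a lift of one of these curves. The \emph{sparse screen theorem} (\ref{sparse}) gives a family of screens, invariant under a subgroup of finite index, that are very far apart and yet cut every lift. A surface that misses the screens cannot carry any of the curves, so the problem is to show that some essential surface does miss them. Distance between the screens is not enough for this, because two boundary planes of $\Mt$ that meet one screen may run side by side all the way to the next. We therefore enlarge each screen until it absorbs these overlaps (\ref{saturate}). Then the screens and boundary planes meet in the pattern of a forest (\ref{forest}), and the surface is found between two trees of this forest.

The finite-volume results are used in the proof and are not reproved. Section (\ref{compare}) describes what is borrowed from earlier constructions.

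\section{Dismantling Kleinian groups}

In this section we deduce the three theorems above from a topological statement, (\ref{surface}), whose proof occupies sections 2 to 4. We begin with some standard facts.

A \emph{core} of a finitely generated Kleinian group $\Gamma$ is a compact $3$-manifold $M\subset\HH^3/\Gamma$ whose inclusion is a homotopy equivalence. Cores exist, and are unique up to a homeomorphism respecting the fundamental group \cite{MMS}. We write $\Mt\subset\HH^3$ for the preimage of $M$, and $\Lambda(\Gamma)$, $\Omega(\Gamma)$ for the limit set and the domain of discontinuity.

A \emph{multicurve} $P$ is a disjoint union of essential, pairwise non-parallel, simple closed curves in the non-torus components of $\partial M$. A non-trivial element of $\pi_1M$ is \emph{marked} (by $P$) if it is conjugate into the fundamental group of a curve of $P$ or of a torus component of $\partial M$.
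\begin{enumerate}
\item[(K1)] If $\Gamma$ is non-abelian and $\partial M$ is incompressible, there is a multicurve whose marked elements are exactly the parabolics of $\Gamma$ \cite{Mc}. In particular, a parabolic in a closed orientable surface group is a power of a simple closed curve.
\item[(K2)] A finitely generated subgroup of a geometrically finite group of infinite covolume is geometrically finite (Thurston; see \cite{Mo}).
\item[(K3)] If $H,H'$ are convex cocompact subgroups of a Kleinian group, then so is $H\cap H'$, and $\Lambda(H\cap H')=\Lambda(H)\cap\Lambda(H')$ \cite{SS}. The trivial group counts as convex cocompact, with empty limit set.
\item[(K4)] If $\partial M$ is incompressible, every essential singular annulus is homotopic, as a map of pairs, into the characteristic submanifold of $M$ \cite{JS}, \cite{Jo}. Each component of this submanifold either has abelian fundamental group or is an $I$-bundle over a surface of negative Euler characteristic.
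\end{enumerate}

\begin{theorem}\label{surface}
Suppose $M$ is a core with incompressible boundary and $P$ is a non-empty multicurve such that
\begin{enumerate}
\item[$(*)$] no marked element preserves two components of $\partial\Mt$.
\end{enumerate}
Then $\pi_1M$ has a subgroup that is isomorphic to the fundamental group of a closed orientable surface of genus at least $2$ and contains no marked element.
\end{theorem}

\begin{proof}[Proof of (\ref{noannuli})]
If $\partial M$ is empty or consists of tori, then $\Gamma$ has finite covolume and we apply \cite{KM} or \cite{MZ2}, \cite{BC}. If $M$ is an $I$-bundle over a closed surface, then the square of every element preserves both components of $\partial\Mt$, so there are no parabolics. The group of a component of $\partial M$ has index at most $2$ and is QF or degenerate.

In the remaining case let $P_0$ be the multicurve given by (K1). It satisfies $(*)$. Suppose $\Sigma$ is a non-torus component of $\partial M$ that misses $P_0$. The characteristic submanifold meets $\Sigma$ in a proper subsurface $\Sigma_0$ with essential boundary. Choose an essential simple closed curve on $\Sigma$, which has non-zero geometric intersection with $\partial\Sigma_0$ if $\Sigma_0\neq\emptyset$. No power of it is homotopic in $\Sigma$ into $\Sigma_0$, so by (K4) no non-trivial power of it preserves two components of $\partial\Mt$. Adding one such curve to $P_0$ for each $\Sigma$ gives a multicurve $P$ that satisfies $(*)$ and meets every non-torus component of $\partial M$.

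Let $S\subset\Gamma$ be the subgroup given by (\ref{surface}). It has no parabolics. The manifold $\HH^3/\Gamma$ has infinite volume and is tame \cite{Bo}. By the covering theorem of Thurston and Canary \cite{Ca}, if $S$ is geometrically infinite then it contains a conjugate of a finite-index subgroup of the group of some non-torus component of $\partial M\setminus P_0$. Each of these groups contains an element marked by $P$, and $S$ does not. So $S$ is geometrically finite without parabolics, hence QF.
\end{proof}

A \emph{cut} in a core $M$ is a properly embedded surface that is either a disc or an incompressible annulus with parabolic core curve. The one or two pieces obtained by cutting $M$ along it are $\pi_1$-injective, and lift to cores of the corresponding subgroups.

\begin{definition}\label{dismantlable}
The \emph{dismantlable} groups form the smallest class of finitely generated Kleinian groups that contains $\Gamma$ whenever one of the following holds.
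\begin{enumerate}
\item[(D1)] $\Gamma$ is abelian (possibly trivial).
\item[(D2)] $\Gamma$ is a degenerate surface group.
\item[(D3)] $\Gamma$ has a dismantlable subgroup of index $2$.
\item[(D4)] A core of $\Gamma$ has a cut all of whose pieces have dismantlable groups.
\end{enumerate}
\end{definition}

Fix $o\in\HH^3$ and let $r_\xi:[0,\infty)\to\HH^3$ be the unit speed ray from $o$ to $\xi\in\Sinf$. Let $B_n(\Gamma)$ be the set of $\xi$ such that $r_\xi$ stays in the closed $n$-neighborhood of $\Gamma o$. These sets are compact and their union is $\Lambda_b(\Gamma)$. A totally disconnected compact metric space has dimension at most zero, and so does a countable union of such subsets of $\Sinf$, by the sum theorem \cite[Chapter II]{HuW}. A \emph{continuum} will mean a compact connected set with more than one point. We have shown:

\begin{lemma}\label{sum}
$\Lambda_b(\Gamma)$ is totally disconnected if and only if no $B_n(\Gamma)$ contains a continuum.
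\end{lemma}

The next two propositions are proved at the end of this section.

\begin{proposition}\label{dust}
If $\Gamma$ is dismantlable then $\Lambda_b(\Gamma)$ is totally disconnected. If in addition $\Gamma$ is geometrically finite, then so is the set $\Lambda_c(\Gamma)$ of limit points that are not parabolic fixed points.
\end{proposition}

\begin{proposition}\label{hierarchy}
Suppose $M$ is a core of $\Gamma$. There are finitely many submanifolds $M_i\subset M$, each of which lifts to a core of a subgroup $\Gamma_i$, such that
\begin{enumerate}
\item[(H1)] either $\Gamma_i$ is abelian, or $M_i$ has incompressible boundary and no parabolic annulus;
\item[(H2)] if every $\Gamma_i$ is dismantlable then so is $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (\ref{classification})]
By (\ref{dust}) a dismantlable group has no closed QF subgroup. Conversely, if $\Gamma$ has none, then each $\Gamma_i$ in (\ref{hierarchy}) is dismantlable by (H1) and (\ref{noannuli}). Hence so is $\Gamma$.
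\end{proof}

The proof of (\ref{hierarchy}) describes how to find the $M_i$. The argument just given shows that $\Gamma$ has a closed QF subgroup exactly when some $\Gamma_i$ is neither abelian nor virtually a degenerate surface group.

\begin{proof}[Proof of (\ref{main})]
Clearly (a) implies (b), and (b) implies (c). A ray ending at a parabolic fixed point has unbounded image, so (c) implies (d).

Assume (c). By (\ref{sum}) some $B_n(\Gamma)$ contains a continuum. Let $\Gamma'$ be generated by the finitely many $g\in\Gamma$ with $d(o,go)\le 2n+1$. Given $\xi\in B_n(\Gamma)$ choose elements
\begin{equation}\label{follow}
g_0=1,\ g_1,\ g_2,\ldots\in\Gamma\qquad\text{with}\qquad d(r_\xi(k),g_ko)\le n .
\end{equation}
Each $g_k^{-1}g_{k+1}$ lies in $\Gamma'$, so $B_n(\Gamma)\subset\Lambda_b(\Gamma')$. By Selberg's lemma $\Gamma'$ has a Kleinian subgroup of finite index, and this has the same bounded limit set. It is not dismantlable by (\ref{dust}), so (\ref{classification}) gives (a). If $\Gamma$ is geometrically finite and (d) holds, apply (\ref{dust}) and (\ref{classification}) in the same way to a Kleinian subgroup of finite index in $\Gamma$.
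\end{proof}

To prove (\ref{dust}) we follow a connected set of limit points through a cut. A \emph{wall} is a component of the preimage of the cut in $\Mt$, and a \emph{chamber} is the closure of a component of the complement of the walls. These are the edges and vertices of a tree.

\begin{lemma}\label{chamber}
Suppose $M$ is a core with a cut, and $C\subset\Sinf$ is a connected set that has more than one point and contains no parabolic fixed point. Suppose $p:C\times[0,\infty]\to\HH^3\cup\Sinf$ is continuous, $p(\xi,0)$ does not depend on $\xi$, $p(\xi,t)\in\Mt$ for $t<\infty$, and $p(\xi,\infty)=\xi$. Then there is a chamber that every path $p(\xi,\cdot)$ visits at arbitrarily large times.
\end{lemma}

\begin{proof}
In the ball model the closure of a wall adds at most one point, and this is a parabolic fixed point. Moreover, for each $\epsilon>0$ only finitely many walls have Euclidean diameter greater than $\epsilon$. For discs this holds because the walls are locally finite and have bounded hyperbolic diameter. For an annulus, each wall lies in a translate of a fixed horoball centered at a parabolic fixed point. Only finitely many of these translates have diameter greater than $\epsilon$, and a sequence of distinct walls in one horoball converges to its center.

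Let $W$ be a wall and $\xi\in C$. Since $\xi\notin\overline W$, some neighborhood $U\times[t,\infty]$ of $(\xi,\infty)$ is mapped off $\overline W$ by $p$. So $p(\xi,\cdot)$ ends on a definite side of $W$, and this side is a locally constant function of $\xi$. Hence it is constant on $C$. Direct each edge of the tree towards that side.

Start at a chamber containing $p(\xi,0)$ and follow directed edges. Fix distinct $\xi,\xi'\in C$. Every wall that we cross meets both $p(\xi,\cdot)$ and $p(\xi',\cdot)$. If we crossed infinitely many, they would leave every compact set, so they would contain points converging to $\xi$ and points converging to $\xi'$. This contradicts the first paragraph. So we reach a chamber with all its edges directed inwards. A path that is beyond one of the walls of this chamber must later cross that wall.
\end{proof}

\begin{proof}[Proof of (\ref{dust})]
We induct on the construction in (\ref{dismantlable}), first for $\Lambda_b$. In case (D1) the limit set is finite, and in case (D3) the two groups have the same bounded limit set. In the other cases suppose that $B_n(\Gamma)$ contains a continuum $C$.

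In case (D2), the sequences (\ref{follow}) for $\xi\in B_n(\Gamma)$ are uniform quasi-geodesics in $\Gamma$, because their steps are bounded and the orbit map is Lipschitz. Their endpoints define an equivariant injection $j:\Lambda_b(\Gamma)\to\partial\Gamma=S^1$. It is continuous on each $B_n(\Gamma)$, since rays to nearby points stay close for a long time. So $j(C)$ contains an open arc. Finitely many translates of this arc cover $S^1$, hence $j(B_{n'}(\Gamma))=S^1$ for some $n'$. Since $\Gamma$ is quasi-isometric to $\HH^2$, every $g\in\Gamma$ is then a bounded distance from one of the quasi-geodesics belonging to $B_{n'}(\Gamma)$. Thus $d(o,go)$ grows linearly with the word length of $g$. So $\Gamma$ is convex cocompact, hence QF, which is a contradiction.

In case (D4), choose an equivariant retraction $\rho:\HH^3\to\Mt$. It moves the points of any bounded neighborhood of $\Gamma o$ a bounded distance. So (\ref{chamber}) applies to $p(\xi,t)=\rho(r_\xi(t))$ and gives a chamber $V$. Its stabilizer $\Gamma_V$ is conjugate to the group of a piece and acts cocompactly on $V$. An excursion of $p(\xi,\cdot)$ from $V$ starts and ends on a single wall, say at times $t<t'$. Then $r_\xi(t)$ and $r_\xi(t')$ are a bounded distance from that wall. If the cut is a disc this bounds $t'-t$. If it is an annulus, the two points are a bounded distance from a horoball that covers a cusp. Were $t'-t$ large, their midpoint would be deep in the cusp, although it is within $n$ of $\Gamma o$. So $t'-t$ is again bounded. Therefore $r_\xi$ stays a bounded distance from $V$, and $C\subset\Lambda_b(\Gamma_V)$. This contradicts the inductive hypothesis.

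Now suppose $\Gamma$ is also geometrically finite. It has no closed QF subgroup by the above, so it has infinite covolume. By (K2) all the groups in its construction are geometrically finite, and only (D4) needs an argument. Suppose $C\subset\Lambda_c(\Gamma)$ is connected with more than one point, and take $o$ in the convex hull of $\Lambda(\Gamma)$. Choose an invariant family of disjoint horoballs at the parabolic fixed points. Let $\pi:\HH^3\to\HH^3$ push each horoball onto its boundary along the geodesics from its center, and be the identity elsewhere. The stabilizer of a parabolic fixed point $c$ acts cocompactly on $\Lambda(\Gamma)\setminus\{c\}$, so $\pi$ maps the convex hull into a bounded neighborhood of $\Gamma o$. The map $p(\xi,t)=\rho\pi(r_\xi(t))$ is continuous at $(\xi,\infty)$, because the Euclidean diameters of the horoballs tend to zero and none of them is centered at $\xi$. By (\ref{chamber}) we get $C\subset\Lambda(\Gamma_V)$ for a chamber $V$. So $C\subset\Lambda_c(\Gamma_V)$, contradicting the inductive hypothesis.
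\end{proof}

\begin{proof}[Proof of (\ref{hierarchy})]
After cutting along compressing discs we may assume $\partial M$ is incompressible. Suppose $\Gamma$ is non-abelian and there is a parabolic annulus. By (K4) it is homotopic into a component $V$ of the characteristic submanifold.

\smallskip
\noindent{\bf Case 1.} $\pi_1V$ is abelian. Then it is a parabolic group. Since $V$ is neither $M$ nor a collar of a boundary torus, its frontier contains an essential annulus. This is a cut, and we replace $M$ by its pieces.

\smallskip
\noindent{\bf Case 2.} $V$ is an $I$-bundle over $F$ with $\chi(F)<0$. We replace $M$ by the components of $\overline{M\setminus V}$, and must check (H2). If $F$ is orientable put $M'=M$. Otherwise the orientation character of $F$, which vanishes on $\partial F$, extends to a homomorphism $\pi_1M\to\ZZ/2$ vanishing on each component of $M\setminus V$. Let $M'$ be the corresponding double cover. In both cases the preimage of $V$ is a product $F'\times I$ with $F'$ connected and orientable, and the components of $\overline{M\setminus V}$ lift homeomorphically.

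The group $\pi_1F'$ contains a parabolic. Applying (K1) to the group of the component of $\partial M'$ that contains $F'\times 0$ gives a parabolic simple closed curve $c\subset F'$. Cut along $c\times I$. Arcs with endpoints on $c$ divide the rest of $F'$ into discs and collars of the components of $\partial F'$. Cutting along the vertical discs over these arcs leaves balls and copies of the components of $\overline{M\setminus V}$. So (H2) follows from (D1), (D3) and (D4).

\smallskip
In both cases each new piece misses an essential annulus of $M$, so its group is a proper subgroup of $\Gamma$. Cut the new pieces along compressing discs until their boundaries are incompressible, and repeat.

If this never stops then, by K\"onig's lemma, there is an infinite sequence of non-abelian pieces $N_0,N_1,\ldots$ with incompressible boundary, $N_{j+1}\subset\operatorname{int}N_j$, and strictly decreasing groups. The components of $\partial N_j$ for $j\geq1$ are disjoint, closed, incompressible surfaces in $N_0$. By Kneser--Haken finiteness \cite{Ja} there is $k$ such that each component $\Sigma$ of $\partial N_{k+2}$ cobounds a product with a component of $\partial N_1\cup\dots\cup\partial N_k$. A closed incompressible surface in a product is parallel to its ends. So if one of these products contains $N_{k+2}$, then $N_{k+2}$ and $N_{k+3}$ are subproducts and have the same group. Otherwise each $\Sigma$ cobounds a product outside $N_{k+2}$ with a component of $\partial N_{k+1}$, and $N_{k+1}$ and $N_{k+2}$ have the same group. Both are contradictions.
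\end{proof}

\section{Coverings containing sparse screens}

The main result of this section is (\ref{sparse}). It is a consequence of a theorem about finite graphs, once we have the finite quotients provided by (\ref{quotients}).

In sections 2 to 4 we fix $M$ and $P$ as in (\ref{surface}). That theorem is topological, so we are free to choose the hyperbolic structure. By Thurston's hyperbolization theorem \cite{Mo} we identify $G=\pi_1M$ with a geometrically finite Kleinian group with core $M$ whose only parabolics are those conjugate into boundary tori. It has infinite covolume, and the curves of $P$ are now \emph{loxodromic}. The closed convex hull of $X\subset\HH^3$ is written $\CH(X)$.

A subgroup of $G$ is \emph{clean} if it is finitely generated and contains no marked element. By (K2) a clean subgroup is convex cocompact.

A \emph{plane} is a component $\Pi$ of $\partial\Mt$ that does not cover a torus. By $(*)$ its stabilizer $G_\Pi$ has no parabolics, so it is convex cocompact; write $\Lambda(\Pi)$ for its limit set. The group $G_\Pi$ acts cocompactly on $\CH(\Pi)$, so the sets $\CH(\Pi)$ form a locally finite family in $\HH^3$. If $\Pi\ne\Pi'$ then $G_\Pi\cap G_{\Pi'}$ is clean, by $(*)$ and (K3).

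A \emph{line} is a component of the preimage of $P$ in $\partial\Mt$. Choose lines $\alpha_1,\dots,\alpha_m$, one over each curve of $P$, and let $a_i$ generate the stabilizer of $\alpha_i$. By (K3), the fixed points of a conjugate of $a_i$ are not in the limit set of any clean subgroup.

\begin{definition}\label{screen}
A \emph{screen} is a non-empty subset $W\subset\Mt$, together with a clean subgroup $H$ called its \emph{group}, such that
\begin{enumerate}
\item[(S1)] $W$ is a subcomplex of a triangulation of $\Mt$ lifted from $M$;
\item[(S2)] $H$ preserves $W$ and $W/H$ is compact;
\item[(S3)] the only components of $\partial\Mt$ that $W$ meets are planes.
\end{enumerate}
\end{definition}

A screen need not be connected. The group $H$ acts cocompactly on $\CH(W)$, so $\CH(W)$ has limit set $\Lambda(H)$. If $a$ generates the stabilizer of a line $\alpha$, it follows that
\begin{equation}\label{escape}
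a^kX\cap W=\emptyset\quad\text{for each compact $X\subset\Mt$ and all large $|k|$.}
\end{equation}
In particular $\alpha\cap W$ is compact. We say $W$ \emph{cuts} $\alpha$ if the two ends of $\alpha$ lie in different components of $\Mt\setminus W$. In that case every screen containing $W$ also cuts $\alpha$. A family of screens is \emph{$R$-sparse} if the convex hulls of distinct members are at distance at least $R$.

\begin{theorem}[sparse screen theorem]\label{sparse}
Suppose $W_i$ is a screen that cuts $\alpha_i$, for $1\le i\le m$. For every $R>0$ there is an $R$-sparse family $\Wcal$ of $G$-translates of the $W_i$, invariant under a finite-index subgroup of $G$, such that every line is cut by a member of $\Wcal$.
\end{theorem}

\begin{proof}
Let $H_i$ be the group of $W_i$, let $Y_i=\CH(W_i)$, and put
$$F_{ij}=\{f\in G:\ d(Y_i,fY_j)\le R\}.$$
By cocompactness $F_{ij}$ is a finite union of double cosets $H_ifH_j$. By (\ref{quotients}) each $H_i$ is separable. So there is a normal subgroup $K_1$ of finite index such that $K_1H_i$ misses a representative of each double coset in $F_{ii}\setminus H_i$, for every $i$. Then $K_1\cap F_{ii}\subset H_i$.

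Again by (\ref{quotients}), there is $D$ such that for every $n$ there is a finite quotient $Q=G/K$, with $K\subset K_1$, in which each $H_i$ has order at most $D$ and each $a_i$ has order at least $n$. Write $\bar g$ for the image of $g$ in $Q$. Form a graph with vertex set $\{1,\dots,m\}\times Q$ by joining distinct vertices $(i,q)$ and $(j,q')$ when $q^{-1}q'$ is in the image of $F_{ij}$. Each double coset has at most $D^2$ elements in its image. So the degrees are bounded by a number $\Delta\ge1$ that does not depend on $n$. Take $n=2\Delta$.

The sets $\{i\}\times q\langle\bar a_i\rangle$ partition the vertices into parts of size at least $2\Delta$. Haxell's theorem \cite{Ha} says that for such a partition of a finite graph of degree at most $\Delta$ there is a set $T$ of pairwise non-adjacent vertices that meets every part. Define
$$\Wcal=\{gW_i:\ (i,\bar g)\in T\}.$$
This family is $K$-invariant. Suppose $(i,\bar g),(j,\bar h)\in T$ and $d(gY_i,hY_j)\le R$. Then $g^{-1}h\in F_{ij}$, so the two vertices are equal. Hence $i=j$ and $g^{-1}h\in K\cap F_{ii}\subset H_i$, so $gW_i=hW_j$. Thus $\Wcal$ is $R$-sparse. Finally, given a line $g\alpha_i$ there is $k$ with $(i,\bar g\bar a_i^k)\in T$. Then $ga_i^kW_i\in\Wcal$ cuts $ga_i^k\alpha_i=g\alpha_i$.
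\end{proof}

The following version of Klein's combination theorem is used both here and in the next section.

\begin{lemma}[clean combination]\label{combine}
Suppose $H$ is clean and $\{G_s\}_{s\in\Scal}$ is a family of non-trivial clean subgroups, permuted by $H$ under conjugation with finitely many orbits. Suppose $U_s\subset\Omega(H)$ are pairwise disjoint open sets with $\Lambda(G_s)\subset U_s$ and $hU_s=U_{hs}$ for $h\in H$. Put $E_s=\Sinf\setminus U_s$. Then there are finite-index subgroups $G'_s\subset G_s$, permuted by $H$, such that
\begin{enumerate}
\item[(C1)] $gE_s\subset U_s$ for every non-trivial $g\in G'_s$;
\item[(C2)] the group $H^+$ generated by $H$ and all the $G'_s$ is clean.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $H$ that fixes $s$ preserves the non-empty compact set $\Lambda(G_s)\subset\Omega(H)$, so it is trivial. Thus $H$ acts freely on $\Scal$.

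Since $E_s$ is a compact subset of $\Omega(G_s)$, all but finitely many $g\in G_s$ satisfy $gE_s\subset U_s$. We claim that all but finitely many also satisfy:
\begin{equation}\label{noaxis}
\text{no axis of a marked loxodromic joins $E_s$ to $gE_s$.}
\end{equation}
If not, there are distinct $g_n\in G_s$ and such axes from $x_n\in E_s$ to $y_n\in g_nE_s$. On a subsequence $x_n\to x\in E_s$ and $y_n\to y\in\Lambda(G_s)$. Then $x\ne y$, so the axes converge to a geodesic. They cover finitely many closed geodesics of $\HH^3/G$, so the sequence is eventually constant. This is impossible because $y_n\in\Omega(G_s)$.

By residual finiteness we may choose $G'_s$ so that every non-trivial element satisfies (C1) and (\ref{noaxis}). Do this for one $s$ in each orbit and extend by conjugation. Then $H^+$ is finitely generated, and each of its elements can be written as
$$g=g_1\cdots g_kh\qquad\text{with}\quad h\in H,\quad 1\ne g_i\in G'_{s_i},\quad s_i\ne s_{i+1}.$$
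Suppose $g$ is marked, and choose it with $k$ as small as possible. Then $k\ge1$ because $H$ is clean. Also $hs_1\ne s_k$. Indeed, if $hs_1=s_k$ and $k=1$, then $h=1$ and $g$ lies in the clean group $G_{s_1}$. If $hs_1=s_k$ and $k\ge2$, then $g_1^{-1}gg_1=g_2\cdots(g_k\cdot hg_1h^{-1})h$ has a shorter expression.

Consider the non-empty, disjoint, compact sets
$$X=g_1E_{s_1}\subset U_{s_1},\qquad X'=h^{-1}g_k^{-1}E_{s_k}\subset U_{h^{-1}s_k}\subset E_{s_1}.$$
Repeated use of (C1) gives $gX\subset X$ and $g^{-1}X'\subset X'$. So $g$ has a fixed point in each. It is therefore loxodromic, and its axis joins $E_{s_1}$ to $g_1E_{s_1}$. This contradicts (\ref{noaxis}).
\end{proof}

We need one consequence of the theory of special cube complexes.

\begin{theorem}\label{special}
Suppose $G^+$ is a Kleinian group of finite covolume and $A,H$ are convex cocompact subgroups. Then $H$ is separable. If $A$ meets every conjugate of $H$ trivially, then there is a finite-index normal subgroup $\dot G\subset G^+$ and a homomorphism $\phi:\dot G\to A$ that is the identity on $A\cap\dot G$ and is trivial on $gHg^{-1}\cap\dot G$ for every $g\in G^+$.
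\end{theorem}

\begin{proof}
The group $G^+$ is the fundamental group of a compact, non-positively curved, virtually special cube complex. This is \cite{BW} and \cite{Ag} in the closed case and \cite{Wi} in the cusped case; see also \cite[Theorem 1.4]{CF}. By \cite{SW}, each convex cocompact subgroup acts cocompactly on a convex subcomplex of the universal cover. For subgroups with this property the two statements are \cite[Corollary 7.9]{HW} and Shepherd's theorem \cite[Theorem 1.6]{Sh}.
\end{proof}

\begin{proposition}\label{quotients}
Suppose $H_1,\dots,H_m$ are clean. Then each $H_i$ is separable in $G$. Moreover, given a finite-index subgroup $K_1\subset G$ there is $D$ with the following property. For every $n\geq1$ there is a finite-index normal subgroup $K$ of $G$, contained in $K_1$, such that in $G/K$ each $H_i$ has order at most $D$ and each $a_j$ has order at least $n$.
\end{proposition}

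\begin{proof}
There are compact hyperbolic $3$-manifolds with connected, totally geodesic boundary of every genus at least $2$ \cite{PZ}. Glue one onto each non-torus component of $\partial M$. The added pieces are acylindrical, so the result $M^+$ is Haken and atoroidal. By \cite{Mo} we may regard $G^+=\pi_1M^+$ as a Kleinian group of finite covolume. An element that preserves two lifts of $M$ in the universal cover preserves two boundary planes of an added piece, so it is trivial. Thus $G$ is malnormal in $G^+$, and it has infinite index.

By malnormality, an element of $G$ is parabolic in $G^+$ only if it is conjugate in $G$ into a boundary torus, and $G$ contains no virtual fiber group of $G^+$. A finitely generated subgroup of $G^+$ is geometrically finite or a virtual fiber group, by tameness \cite{Ag0}, \cite{CG} and the covering theorem \cite{Ca}. Hence the clean subgroups and the groups $\langle a_j\rangle$ are convex cocompact in $G^+$. Separability follows from (\ref{special}).

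The fixed points of $a_1$ are not in $\Lambda(H_i)$. So after conjugating the $H_i$ by rapidly increasing powers of $a_1$, which does not affect the statement, their limit sets are pairwise disjoint. Apply (\ref{combine}) to the trivial group and the non-trivial $H_i$. This gives one clean group $H$ that contains a finite-index subgroup of every $H_i$. By malnormality $\langle a_j\rangle$ meets every $G^+$-conjugate of $H$ trivially. Let $\phi_j:\dot G_j\to\langle a_j\rangle=\ZZ$ be given by (\ref{special}).

Choose a finite-index normal subgroup $K_0$ of $G$ inside $K_1$ and all the $\dot G_j$. Since $\ZZ$ is torsion-free, $\phi_j$ vanishes on $gH_ig^{-1}\cap K_0$ for all $i$ and all $g\in G$. Put $D=[G:K_0]$ and
$$K=\{k\in K_0:\ \phi_j(gkg^{-1})\in n\ZZ\ \text{ for all $j$ and all $g\in G$}\}.$$
This is normal in $G$. It has finite index because $K_0/K$ is a finitely generated abelian group of exponent dividing $n$. It contains each $H_i\cap K_0$. If $a_j^r\in K$ then $r=\phi_j(a_j^r)\in n\ZZ$.
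\end{proof}

\section{Screens and the overlaps of boundary planes}

Two planes whose limit sets intersect stay a bounded distance apart along an unbounded set. A screen is \emph{saturated} if it accounts for all such overlaps among the planes that it meets. In (\ref{saturate}) we construct saturated screens, and in (\ref{forest}) we describe how a sparse family of them meets the planes.

\begin{definition}
A screen $W$ with group $H$ is \emph{saturated} if $\Lambda(\Pi)\cap\Lambda(\Pi')\subset\Lambda(H)$ whenever $\Pi,\Pi'$ are distinct planes that meet $W$.
\end{definition}

We use the annulus decomposition of $M$ \cite{JS}, \cite{Jo}, together with hyperbolization \cite{Mo}. By $(*)$ no essential annulus meets a boundary torus. So there is a finite union $A$ of disjoint essential annuli such that each piece $N$ of $M$ cut along $A$ is of one of two kinds.
\begin{enumerate}
\item[(J1)] $N$ is a solid torus, or an $I$-bundle whose vertical boundary consists of the copies of annuli of $A$.
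\item[(J2)] After the copies of annuli of $A$ and the torus components of $\partial M$ are deleted, $N$ has a complete hyperbolic metric of finite volume with totally geodesic boundary.
\end{enumerate}
A \emph{strip} is a component of the preimage of $A$ in $\Mt$. The strips divide $\Mt$ into copies $\Nt$ of the universal covers of the pieces, which are the vertices of a tree. Because the annuli are essential, the two edges of a strip lie in different planes. Consequently a plane that meets $\Nt$ meets it in a connected set, which we call a \emph{face} of $\Nt$.

\begin{lemma}\label{three}
Suppose $N$ is of kind (J2). An element of $\pi_1N$ that preserves two planes meeting $\Nt$ is conjugate in $\pi_1N$ into an annulus of $A$ or a boundary torus. No non-trivial element of $G$ preserves each of three planes meeting $\Nt$.
\end{lemma}

\begin{proof}
In the metric of (J2), the faces of $\Nt$ are geodesic planes in $\HH^3$ that bound disjoint half-spaces. A non-trivial element of $\pi_1N$ that preserves two of them is parabolic in this metric, and fixes the point where their boundary circles are tangent. Three of these circles have no common point. This proves the first statement, and the second for elements that preserve $\Nt$. If $g\Nt\ne\Nt$, then a $g$-invariant plane that meets $\Nt$ also meets $g\Nt$. So it meets every strip between them, and a strip meets only two planes.
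\end{proof}

\begin{theorem}\label{saturate}
Every line is cut by a saturated screen.
\end{theorem}

\begin{proof}
By (\ref{escape}) the statement is not affected by an isotopy of $P$, so assume $P$ meets $\partial A$ minimally. Then a line meets each strip at most once. In particular, if a line meets some strip then its stabilizer acts on the tree of pieces by translations. Let $\alpha$ be a line, covering the curve $c\subset P$.

First suppose $\alpha$ meets a strip $W$, with edges in the planes $\Pi$ and $\Pi'$. Then $W$ separates the ends of $\alpha$. The group $H=G_\Pi\cap G_{\Pi'}$ is clean and contains the stabilizer of $W$. So $HW$ is a screen with group $H$ that cuts $\alpha$. It meets only $\Pi$ and $\Pi'$, so it is saturated by (K3).

Now suppose $c$ misses $A$, so that it lies in a piece $N$ and $\alpha\subset\Nt$. If $N$ were of kind (J1), a power of $c$ would preserve two planes. So $N$ is of kind (J2). Let $Z\subset\partial N$ be the union of the boundary tori, the copies of annuli of $A$, and annular neighborhoods of the curves of $P$ contained in $N$.

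\smallskip
\noindent{\bf Claim 1.} {\it There is a screen $W\subset\Nt$ that cuts $\alpha$, whose group $H$ lies in $\pi_1N$ and has no non-trivial element conjugate in $\pi_1N$ into $Z$.}

By $(*)$ no curve of $P$ is parallel to $\partial A$. So the curves of $P$ in $N$ are isotopic to disjoint simple closed geodesics on the totally geodesic boundary. Let $DN$ be the double of $N$ along the closure of $\partial N\setminus Z$. Its interior is obtained from the finite-volume hyperbolic double of $N$ by drilling out these geodesics. So it has a complete hyperbolic metric of finite volume \cite{Ko}. The components of $Z$ give the boundary tori of $DN$. Let $T$ be the torus containing $c$, and choose a slope $\mu$ on $T$ different from that of $c$.

Cooper and Futer \cite[Theorem 1.2]{CF} proved that for every slope on a cusp of a finite-volume hyperbolic $3$-manifold there is an immersed QF surface, with at least one cusp, all of whose cusps are multiples of that slope. Apply this to $\mu$, and take the surface to be embedded in the cover corresponding to its fundamental group. After truncating the cusps we have an immersion of a compact surface $(S,\partial S)\to(DN,T)$ whose lifts $\widetilde S$ are properly embedded in $\widetilde{DN}$. Since $S$ is QF, the parabolics of $\pi_1S$ are peripheral, and distinct components of $\partial\widetilde S$ lie in distinct components of $\partial\widetilde{DN}$. Make $S$ transverse to $\partial N\setminus Z$ and $\partial S$ transverse to $c$.

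Regard $\Nt$ as a subset of $\widetilde{DN}$. Choose $\widetilde S$ to meet the component of $\partial\widetilde{DN}$ that contains $\alpha$. It does so in a single curve, of slope $\mu$, and this crosses $\alpha$ an odd number of times. So some component $W$ of $\widetilde S\cap\Nt$ crosses $\alpha$ an odd number of times. Let $H$ be the stabilizer of $W$ in $\pi_1S$. Then $H\subset\pi_1N$, and $W/H$ is a compact subsurface of $S$, so $H$ is finitely generated. The surface $W$ misses the strips and the preimages of the tori of $\partial M$, because these cover parts of $\partial DN\setminus T$. Hence $W$ is properly embedded in $\Mt$. Since $\Mt$ is simply connected, $W$ separates the ends of $\alpha$.

Suppose $1\neq h\in H$ is conjugate in $\pi_1N$ into $Z$. Then it is a parabolic of $\pi_1S$. So the component of $\partial\widetilde{DN}$ that it preserves covers $T$, and $h$ has slope $\mu$. But $Z\cap T$ is an annulus with the slope of $c$, a contradiction.

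It remains to see that $H$ is clean. A marked element $h\in H$ preserves a line, or a component of $\partial\Mt$ covering a torus; call it $\beta$. Since $h$ preserves $\Nt$, the set $\beta$ meets no strip. If $\beta\subset\Nt$ then $h$ is conjugate in $\pi_1N$ into $Z$. Otherwise $h$ preserves the strip that separates $\Nt$ from $\beta$ and is adjacent to $\Nt$, and again $h$ is conjugate in $\pi_1N$ into $Z$. This proves the claim.

\smallskip
Let $\Pcal$ be the set of planes that meet $W$. Let $\Scal$ be the set of pairs $s=\{\Pi,\Pi'\}$ of distinct planes of $\Pcal$ for which the clean group $G_s=G_\Pi\cap G_{\Pi'}$ is non-trivial. By (K3), $\Lambda(G_s)=\Lambda(\Pi)\cap\Lambda(\Pi')$.

\smallskip
\noindent{\bf Claim 2.} {\it There are sets $U_s$ such that the hypotheses of (\ref{combine}) hold, and such that if $\Pi\in\Pcal$ and $\Lambda(\Pi)$ meets $U_s$ then $\Pi\in s$.}

By Claim 1 and (\ref{three}) we have $G_s\cap H=1$, so $\Lambda(G_s)\subset\Omega(H)$. By (\ref{three}) and (K3), no point lies in the limit sets of three planes of $\Pcal$. So the sets $\Lambda(G_s)$ are pairwise disjoint, and $\Lambda(G_s)$ misses $\Lambda(\Pi)$ for $\Pi\in\Pcal\setminus s$.

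The convex sets $\CH(\Pi)$ are locally finite in $\HH^3$, so their Euclidean diameters in the ball model tend to zero. Those with $\Pi\in\Pcal$ meet $W$, so they accumulate only on $\Lambda(H)$. Thus the family $\{\Lambda(\Pi):\Pi\in\Pcal\}$ is locally finite in $\Omega(H)$. Since $\Omega(H)/H$ is compact, $\Scal$ has finitely many $H$-orbits. We may take $U_s$ to be the $\epsilon$-neighborhood of $\Lambda(G_s)$ in an $H$-invariant Riemannian metric on $\Omega(H)$, for small $\epsilon$. This proves the claim.

\smallskip
Let $G'_s$ and $H^+$ be given by (\ref{combine}). Then $H^+W$ is a screen with group $H^+$ that cuts $\alpha$, and the set of planes it meets is $H^+\Pcal$. Since $\Lambda(G_s)\subset\Lambda(H^+)$, the next claim shows that it is saturated.

\smallskip
\noindent{\bf Claim 3.} {\it If $\Pi,\Pi'\in H^+\Pcal$ are distinct and their limit sets meet, then $\{\Pi,\Pi'\}$ is an $H^+$-translate of an element of $\Scal$.}

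After translating the pair we have $\Pi\in\Pcal$ and $\Pi'=g_1\cdots g_k\Pi''$, with $\Pi''\in\Pcal$ and $g_i\in G'_{s_i}$. Choose the translate and this expression so that $k$ is least. If $k=0$ we are done. Otherwise minimality gives $g_i\ne1$, $s_i\ne s_{i+1}$ and $\Pi''\notin s_k$. By Claim 2, $\Lambda(\Pi'')\subset E_{s_k}$. Then (C1) gives $\Lambda(\Pi')\subset U_{s_1}$. So $\Lambda(\Pi)$ meets $U_{s_1}$, hence $\Pi\in s_1$ and $g_1\Pi=\Pi$. Translating the pair by $g_1^{-1}$ now reduces $k$, a contradiction.
\end{proof}

The \emph{incidence graph} $\Gcal(\Wcal)$ of a family of screens is the bipartite graph with a vertex for each plane and for each member of $\Wcal$, in which a plane and a screen are joined by one edge if they meet.

\begin{theorem}\label{forest}
Given finitely many saturated screens there is $R>0$ such that, for every $R$-sparse family $\Wcal$ of their translates,
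\begin{enumerate}
\item[(F1)] $\Gcal(\Wcal)$ is a forest;
\item[(F2)] no parabolic of $G$ preserves both $\Wcal$ and a component of $\Gcal(\Wcal)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For distinct $W,W'\in\Wcal$ let $\sigma(W,W')$ be the shortest segment from $\CH(W)$ to $\CH(W')$, and call its initial point its \emph{foot}. Its perpendicular bisector bounds a half-space containing $W'$. Let $B(W,W')$ be the closure of this half-space in $\HH^3\cup\Sinf$. When $R$ is large, two standard facts about convex sets in $\HH^3$ apply. Every geodesic segment from $\CH(W)$ to $\CH(W')$ contains $\sigma(W,W')$ in its $2$-neighborhood. Also, the nearest point projection to $\CH(W)$ maps $B(W,W')$ to within distance $1$ of the foot.

\smallskip
\noindent{\bf Claim.} {\it For large $R$ the following holds. Suppose $W',W''\in\Wcal\setminus\{W\}$, possibly with $W'=W''$. Suppose a plane $\Pi'$ meets $W$ and $W'$, and a different plane $\Pi''$ meets $W$ and $W''$. Then $B(W,W')\cap B(W,W'')=\emptyset$.}

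If not, there are counterexamples $W'_n,W''_n,\Pi'_n,\Pi''_n$ with $R\to\infty$, and we may assume that $W$ is a fixed screen, with group $H$. After translating by $H$, the feet of $\sigma(W,W'_n)$ stay in a compact set. So do the feet of $\sigma(W,W''_n)$, by the second fact. On a subsequence the two sequences of segments converge to rays, and $B(W,W'_n)$ and $B(W,W''_n)$ shrink to the endpoints of these rays. Since these sets intersect, the rays have a common endpoint $\xi$. Distance from $\CH(W)$ tends to infinity along the rays, so $\xi\notin\Lambda(H)$.

By the first fact, $\sigma(W,W'_n)$ lies in the $2$-neighborhood of $\CH(\Pi'_n)$. By local finiteness we may assume that $\Pi'_n=\Pi'$ is constant, and then $\xi\in\Lambda(\Pi')$. In the same way we may assume $\Pi''_n=\Pi''$, and $\xi\in\Lambda(\Pi'')$. This contradicts the saturation of $W$, and proves the claim.

\smallskip
Let $\ldots,W_{i-1},W_i,W_{i+1},\ldots$ be the screens along a path in $\Gcal(\Wcal)$ without backtracking. By the claim $B(W_i,W_{i+1})$ misses $B(W_i,W_{i-1})$. So it lies in the interior of $B(W_{i-1},W_i)$, relative to $\HH^3\cup\Sinf$. These sets are therefore strictly nested, so there is no circuit. This is (F1).

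Suppose $g$ preserves $\Wcal$ and a component of the forest. If $g$ fixes no vertex of this bipartite tree, it translates along a bi-infinite path. Then it maps one of the sets $B(W_i,W_{i+1})$ into its own interior, so it is loxodromic. If $g$ fixes a vertex, it preserves a set $\CH(\Pi)$ or $\CH(W)$. This set is closed and convex and has compact image in $\HH^3/G$. But a non-empty closed convex set invariant under a parabolic contains a ray going out a cusp. This proves (F2).
\end{proof}

\section{Constructing the closed surface}

We now combine (\ref{sparse}), (\ref{saturate}) and (\ref{forest}).

\begin{proposition}\label{family}
There is a finite-index subgroup $K\subset G$ and a $K$-invariant family $\Wcal$ of pairwise disjoint screens, with finitely many $K$-orbits, such that
\begin{enumerate}
\item[(W1)] every line is cut by a member of $\Wcal$;
\item[(W2)] no parabolic of $K$ preserves a component of $\Gcal(\Wcal)$;
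\item[(W3)] there are two planes in different components of $\Gcal(\Wcal)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The stabilizer of the plane containing $\alpha_1$ is a closed orientable surface group. If it is all of $G$ then $M$ is a product. So in any case there is a second plane $\Pi$. By $(*)$ and (K3) the fixed points of $a_1$ are not in $\Lambda(\Pi)$. Hence for large $k$ the planes $\Pi$ and $\Pi'=a_1^k\Pi$ have disjoint limit sets. A properly embedded polygonal arc $W_0$ from $\Pi$ to $\Pi'$ is then a saturated screen with trivial group.

By (\ref{saturate}) there are saturated screens $W_i$ cutting $\alpha_i$, for $1\le i\le m$. Let $R$ be the constant of (\ref{forest}) for $W_0,\dots,W_m$. Choose $b$ so that each ball of radius $b$ centered in $\Mt$ contains a translate of $W_0$. Apply (\ref{sparse}) to $W_1,\dots,W_m$ with the constant $2(R+b)$. This gives $K$ and $\Wcal$ satisfying (W1), and (W2) follows from (F2).

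The family $\Wcal$ has more than one member, since by (\ref{escape}) no screen is $K$-invariant. A path in $\Mt$ from one member to another passes through a point at distance exactly $R+b$ from the convex hull of the first. This point is at distance at least $R+b$ from the convex hull of every member. So there is $g\in G$ such that $\Wcal\sqcup\{gW_0\}$ is $R$-sparse. Its incidence graph is a forest by (F1), and in it $gW_0$ is adjacent to both $g\Pi$ and $g\Pi'$. Therefore these two planes are in different components of $\Gcal(\Wcal)$.
\end{proof}

\begin{proof}[Proof of (\ref{surface})]
Take $K$ and $\Wcal$ from (\ref{family}), and let $X\subset\Mt$ be the union of all the planes and all the members of $\Wcal$. Then $X/K$ is a compact subpolyhedron of $\Mt/K$. It contains every non-torus boundary component and misses the others. So the frontier of a regular neighborhood of $X/K$ is a closed two-sided surface that misses $X/K$. Let $U\subset\Mt$ be the preimage of this regular neighborhood. Each component of $U$ contains exactly one component of $X$, and so determines a component of $\Gcal(\Wcal)$.

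Let $\gamma$ be an arc joining the two planes in (W3), transverse to the frontier of $U$. It starts in a component $U_0$ of $U$ and ends outside $U_0$. So it crosses some component $F$ of the frontier of $U_0$ an odd number of times. Let $L$ be the stabilizer of $F$ in $K$.

We claim that $L$ contains no marked element. It preserves $U_0$, so by (W2) it contains no parabolic. Suppose a non-trivial $g\in L$ preserves a line $\alpha$. By (W1) some $W\in\Wcal$ cuts $\alpha$. Choose a path $\delta$ in $\Mt$ from $\alpha$ to $F$. For large $|k|$ the path $g^k\delta$ joins $\alpha$ to $F$ and misses $W$, by (\ref{escape}). Since $F$ is connected and misses $W$, both ends of $\alpha$ lie in the component of $\Mt\setminus W$ that contains $F$. This contradiction proves the claim.

Now $F/L$ is a closed two-sided surface embedded in the orientable, aspherical $3$-manifold $\Mt/L$. It has odd intersection number with the image of $\gamma$, which is a path with endpoints on the boundary. Compress $F/L$ as much as possible. This does not change its homology class mod $2$, so some component $S$ of the result has odd intersection number with that path. In particular $S$ is not a sphere. By the loop theorem $\pi_1S$ injects into $L$. Since $L$ has no parabolics, $S$ is not a torus. So $S$ is a closed orientable surface of genus at least $2$, and $\pi_1S$ contains no marked element.
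\end{proof}

\section{Comparison with earlier constructions}\label{compare}

Joining parallel copies of a bounded surface by parts of $\partial M$ is the tubing construction of Freedman and Freedman \cite{FF}, which was used in cusped manifolds by Cooper, Long and Reid \cite{CLR}. Baker and Cooper \cite{BC} find their closed surface in the boundary of a manifold assembled from cusped QF pieces and rank-$2$ cusps, and they exclude parabolics by using two different slopes. Our surface also comes from the frontier of an assembly, and in Claim 1 of (\ref{saturate}) a second slope again excludes parabolics. The cusped surfaces used there are due to Cooper and Futer, whose proof relies on \cite{BC} and \cite{KM}.

In infinite volume the parabolic curves lie on the same boundary surfaces that are used for tubing, so every one of their lifts has to be cut. Subgroup separability will make the lifts of a given screen far apart, but the covering it produces has new lifts of the curves that miss the screen. The sparse screen theorem meets both requirements at once. Its algebraic input is Shepherd's theorem, which builds on the canonical retraction of Haglund and Wise.

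Lemma (\ref{combine}) is a variant of the combination theorems of Klein and of Gitik \cite{Gi}. Deleting a small part of a finite cover while keeping the group freely indecomposable is an idea that appears in Wilton's work on graphs of free groups \cite{Wil}. The use of Kneser--Haken finiteness to stop a hierarchy, as in (\ref{hierarchy}), is classical \cite{Ja}. The approach to Agol's question through pared manifolds, and the case of books of $I$-bundles, are in Kerber's thesis \cite{Ke}. Unlike \cite{KM} and \cite{KW}, our argument gives no control of the quasi-conformal constant of the surface.

\end{document}
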